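# The sharp algebraic regularity lemma and a non-abelian Weil bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tao's algebraic regularity lemma splits a graph definable over $\mathbb F_q$ into boundedly many $O(q^{-1/4})$-regular pairs. Tao raised the question of whether the exponent can be improved to $1/2$. We prove that it can, in every characteristic, and this is optimal. The proof rests on a general principle: operator norm bounds for matrices of trace functions automatically improve to half-integer powers of $q$. We also obtain a Weil bound for unitary representations of linear groups, and we lower the threshold in Tao's theorem on expanding polynomials from $|A||B|\ge Cq^{15/8}$ to $|A||B|\ge Cq^{3/2}$.

## 1. Introduction

### 1.1. The regularity lemma

A subset of $\mathbb F_q^a$ is *definable of complexity at most $M$* if $a\le M$ and the set is defined by a first-order ring formula of length at most $M$, with parameters.

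**Theorem 1.** *For every $M$ there is a $C$ with the following property. Let $V,W$ be nonempty sets and let $E\subseteq V\times W$, all definable of complexity at most $M$ over a finite field $\mathbb F_q$. There are partitions $V=\bigsqcup V_i$ and $W=\bigsqcup W_j$ into definable sets of complexity at most $C$, with $|V_i|\ge |V|/C$ and $|W_j|\ge |W|/C$, such that for all $i,j$ and all $A\subseteq V_i$, $B\subseteq W_j$,*
$$\Big||E\cap(A\times B)|-d_{ij}|A||B|\Big|\le Cq^{-1/2}\sqrt{|A||B||V_i||W_j|}\le Cq^{-1/2}|V_i||W_j|.$$
*Here $d_{ij}$ is the density of $E$ in $V_i\times W_j$.*

The best previous error term was $Cq^{-1/4}|V_i||W_j|$. Tao proved it in large characteristic [Ta, Lemma 5]. Pillay and Starchenko, Hrushovski, and Tao then extended it to all characteristics; see [PS]. The question of replacing $1/4$ by $1/2$ appears in [Ta, Example 7].

The exponent $1/2$ is optimal. In the Paley graph, any pair of parts of size $\gg q$ has density $1/2+o(1)$. Khintchine's inequality then gives subsets of these parts with discrepancy $\gg q^{3/2}$.

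### 1.2. The rounding principle

Let $\mathcal K$ be a mixed $\ell$-adic complex on $\mathbb A^a\times\mathbb A^b$ over $\mathbb F_q$, and let $c(\mathcal K)$ be its complexity in the sense of Sawin [Sa]. Regard its trace function over $\mathbb F_{q^n}$ as a matrix $T_n$.

**Theorem 2.** *Let $w\in\mathbb Z$. If $\|T_n\|_{\rm op}=o(q^{n(w+1)/2})$ as $n\to\infty$, then*
$$\|T_1\|_{\rm op}\le C_{a,b}\,c(\mathcal K)\,q^{w/2}.$$

No uniformity is required in the hypothesis.

Our starting point is the method of Yao Zhi [Zh]. That paper bounds an incidence operator by reducing it to matrices of trace functions and applying Deligne's orthogonality relations to pairs of rows. This fourth-moment argument gives $q^{5/8}$ where $q^{1/2}$ is expected. Tao's exponent $1/4$ also comes from a fourth moment.

We apply the same orthogonality relations to all iterates of the operator. Sawin's complexity bounds are linear, so the $k$-th iterate costs only a factor $C^k$, which is harmless after taking $k$-th roots. We organize the iteration with a version of the trace norms of Fouvry, Kowalski and Michel [FKM]. Incidentally, Theorem 2 turns the exponent $5/8$ of [Zh] into $1/2$.

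### 1.3. Sparse graphs and a non-abelian Weil bound

A *variety* will be a reduced closed subscheme of some $\mathbb A^a$ over $\mathbb F_q$. It has *size at most $M$* if $a\le M$ and it is the zero set of at most $M$ polynomials of degree at most $M$. A map has size at most $M$ if it is given by polynomials of degree at most $M$. Sets of the form $\{h\ne0\}$, such as $\mathrm{GL}_m$, are made into varieties by adjoining the coordinate $1/h$.

**Theorem 3.** *Let $\pi:Z\to X$ and $\rho:Z\to Y$ be smooth surjective maps of constant relative dimensions, with geometrically connected fibres. Suppose that the varieties and maps have size at most $M$. Form the bipartite multigraph on $X(\mathbb F_q)\sqcup Y(\mathbb F_q)$ with one edge $\{\pi(z),\rho(z)\}$ for each $z\in Z(\mathbb F_q)$. For $q\ge C_M$, every eigenvalue $\lambda\ne\pm1$ of its simple random walk satisfies $|\lambda|\le C_Mq^{-1/2}$.*

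**Corollary 4.** *Let $V$ be a smooth, geometrically irreducible variety and let $\phi:V\to\mathrm{GL}_m$ be a map, all of size at most $M$. Let $G\le \mathrm{GL}_m(\mathbb F_q)$ contain $\phi(V(\mathbb F_q))$, and let $\sigma$ be a finite-dimensional unitary representation of $G$. Then*
$$\Big\|\sum_{v\in V(\mathbb F_q)}\sigma(\phi(v))\Big\|_{\rm op}\le C_M\,q^{\dim V-1/2},$$
*unless there is a vector $\xi\neq0$ for which $\sigma(\phi(v))\xi$ is independent of $v\in V(\mathbb F_q)$.*

The constant does not depend on $\sigma$. For commutative algebraic groups this is the classical estimate for character sums. Taking $\phi(v)=vgv^{-1}$ gives Gluck's bound $|\chi(g)|\ll q^{-1/2}\chi(1)$ for groups of Lie type [Gl], in bounded rank. I know of no earlier general statement of this kind.

**Corollary 5.** *Join $x\in\mathbb F_q^k$ to $y$ in a second copy of $\mathbb F_q^k$ when*
$$x_i+y_i=f_i(x_1,y_1,\dots,x_{i-1},y_{i-1})\qquad(2\le i\le k),$$
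*where the $f_i$ are polynomials of degree at most $d$. Every adjacency eigenvalue of this graph other than $\pm q$ is $O_{k,d}(\sqrt q)$.*

This class contains the Lazebnik–Ustimenko graphs $D(k,q)$, for which Ustimenko conjectured the bound $2\sqrt q$. That bound has been proved for $k\le4$, and for $k=5$ with $q$ odd; see [MSW, GT, LW]. Corollary 5 gives the conjectured order of magnitude for every fixed $k$. It does not give the constant $2$.

### 1.4. Expanding polynomials

Call $P\in\mathbb F_q[x,y]$ *special* if it equals $Q(F(x)+G(y))$ or $Q(F(x)G(y))$ for some polynomials $Q,F,G$ over $\overline{\mathbb F}_q$.

**Theorem 6.** *For every $d$ there is a $C$ with the following property. If $\operatorname{char}\mathbb F_q\ge C$ and $P$ is a non-special polynomial of degree at most $d$, then*
$$|P(A,B)|\ge C^{-1}\min\big\{q,\ |A||B|q^{-1/2}\big\}$$
*for all $A,B\subseteq\mathbb F_q$ with $|A|,|B|\ge C$.*

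Under the same hypotheses, Tao [Ta, Theorem 1] proved $|P(A,B)|\gg q$ for $|A||B|\ge Cq^{15/8}$. Theorem 6 needs only $|A||B|\ge Cq^{3/2}$. It also gives growth of $P(A,A)$ as soon as $|A|\ge q^{1/2+\varepsilon}$, and subfields show that this range is optimal.

Over prime fields, the incidence theorems of Lewko [Le] and Le Quang-Ham [LQ] are stronger than spectral bounds for small sets. Their bounds for $m$ points and $n$ curves contain a term $mn/p$, where $p$ is the characteristic, so they do not give Theorem 6 for general $q$.

## 2. Background

Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. A *complex* on a variety $X$ is a mixed object of $D^b_c(X,\overline{\mathbb Q}_\ell)$ in the sense of [BBD, §5.1], so its weights are integers. Its trace function on $X(\mathbb F_{q^n})$ is $t_{\mathcal K,n}$. We omit the index $n$ when $n=1$.

The *constituents* of $\mathcal K$ are the composition factors over $\mathbb F_q$ of its perverse cohomology sheaves, with multiplicity. The function $t_{\mathcal K,n}$ is a signed sum of their trace functions. *Geometric constituents* are defined in the same way over $\overline{\mathbb F}_q$. An *atom* is a geometrically simple perverse sheaf that is pure of weight $0$.

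We write $\langle f,g\rangle=\sum f\bar g$ and $\|f\|^2=\langle f,f\rangle$. Constants in $\ll$ and $O(\cdot)$ depend only on the sizes of the varieties, maps and formulas involved. The symbol $o(\cdot)$ refers to $n\to\infty$ with everything else fixed.

We use the following published results.

**(A) Complexity** [Sa, Theorems 1.1, 6.8 and 6.15]. The nonnegative integer $c(\mathcal K)$ depends only on the geometric isomorphism class of $\mathcal K$. It is invariant under shifts, subadditive on direct sums, and does not increase on passing to a direct summand. Over $\overline{\mathbb F}_q$ we have
$$c(\overline{\mathbb Q}_\ell)\ll1,\qquad c(\mathbb D\mathcal K),\ c(f^*\mathcal K),\ c(f_!\mathcal K)\ll c(\mathcal K),\qquad c(\mathcal K\otimes\mathcal L)\ll c(\mathcal K)c(\mathcal L),$$
where $\mathbb D$ is Verdier duality. Every stalk of $\mathcal K$ has total dimension $O(c(\mathcal K))$. The sum of the complexities of the geometric constituents of $\mathcal K$ is $O(c(\mathcal K))$.

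**(B) Weights** [De; BBD, §5.3 and 5.4.1].

- Mixed perverse sheaves have weight filtrations. Simple ones are pure, and pure ones are geometrically semisimple.
- If $\mathcal K$ has weights $\le0$, then ${}^pH^i(\mathcal K)$ has weights $\le i$.
- For each simple $\mathcal N$ there is an integer $m=m(\mathcal N)\ge1$ with the following property. If $m\nmid n$, then $t_{\mathcal N,n}=0$. If $m\mid n$, then over $\mathbb F_{q^n}$ the sheaf $\mathcal N$ is a sum of $m$ geometrically simple perverse sheaves.
- Two geometrically simple perverse sheaves that are geometrically isomorphic differ by a constant twist $\alpha^{\deg}$. This twist multiplies the $n$-th trace function by $\alpha^n$.

**(C) Operations on atoms.** If $\mathcal A,\mathcal B$ are atoms, then so are $\mathcal A\boxtimes\mathcal B$ and $\mathbb D\mathcal A$. By a theorem of Gabber, $t_{\mathbb D\mathcal A,n}=\overline{t_{\mathcal A,n}}$; see [Ka, Lemma 1.8.1]. If $\pi$ is smooth and surjective of relative dimension $d$, with geometrically connected fibres, then
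$$\pi^\dagger\mathcal A:=\pi^*\mathcal A[d](d/2)$$
is an atom [BBD, 4.2.5–4.2.6].

**(D) Orthogonality** [De; Sa, Theorem 1.2]. For an atom $\mathcal A$,
$$\|t_{\mathcal A,n}\|^2=1+O(c(\mathcal A)^2q^{-n/2}).$$
For atoms $\mathcal A,\mathcal B$ that are not geometrically isomorphic,
$$\langle t_{\mathcal A,n},t_{\mathcal B,n}\rangle=O(c(\mathcal A)c(\mathcal B)q^{-n/2}).$$

We record three consequences.

**(E1)** An atom satisfies $\|t_{\mathcal A}\|_\infty\ll c(\mathcal A)$. Indeed, its ordinary cohomology sheaf $\mathcal H^i(\mathcal A)$ has weights $\le i$ and vanishes for $i>0$. An atom with full support on $\mathbb A^1$ is concentrated in degree $-1$, so it satisfies $\|t_{\mathcal A}\|_\infty\ll c(\mathcal A)q^{-1/2}$.

**(E2)** For atoms $\mathcal A,\mathcal B$, the geometric class of $\mathcal A\boxtimes\mathcal B$ determines those of both factors, and $c(\mathcal A),c(\mathcal B)\ll c(\mathcal A\boxtimes\mathcal B)$. Indeed, its restriction to a geometric slice $\{x\}\times Y$ with $\mathcal A_x\ne0$ is a nonzero sum of shifts of $\mathcal B$, and similarly for $\mathcal A$.

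**(E3)** If $c(\mathcal K)\ll1$, then $\mathcal K$ has $O(1)$ constituents. Each constituent $\mathcal N$ of weight $w$ satisfies $\|t_{\mathcal N,n}\|\ll q^{nw/2}$. This follows from (A), (B) and (D).

## 3. Proof of the rounding principle

For $f:X(\mathbb F_q)\to\mathbb C$, define
$$\|f\|_*=\inf\Big\{\sum_i|\lambda_i|\,c(\mathcal A_i):\ f=\sum_i\lambda_it_{\mathcal A_i}\Big\},$$
where the sums are finite and the $\mathcal A_i$ are atoms on $X$. Skyscraper sheaves at rational points are atoms, so $\|f\|_*$ is finite. By (E1), $\|f\|_\infty\ll\|f\|_*$. Thus $\|\cdot\|_*$ is a norm. By (A) and (C),
$$\|\bar f\|_*\ll\|f\|_*.\tag{1}$$

**Lemma 7.** *Let $\mathcal L$ be a complex on $Y$ and let $w\in\mathbb Z$. Suppose that*
$$\langle t_{\mathcal L,n},t_{\mathcal B,n}\rangle=o(q^{n(w+1)/2})$$
*for every atom $\mathcal B$ on $Y$. Then $\|t_{\mathcal L}\|_*\ll c(\mathcal L)q^{w/2}$.*

*Proof.* Let $m$ be a common multiple of the integers $m(\mathcal N)$ for the constituents $\mathcal N$ of $\mathcal L$. For $n\equiv1\pmod m$, only the geometrically simple constituents contribute to $t_{\mathcal L,n}$. List these as
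$$\mathcal N_k\cong\mathcal B_{j(k)}\otimes\alpha_k^{\deg},$$
where the $\mathcal B_j$ are pairwise geometrically non-isomorphic atoms, and $|\alpha_k|=q^{w_k/2}$ with $w_k\in\mathbb Z$. For such $n$ we have
$$t_{\mathcal L,n}=\sum_je_j(n)\,t_{\mathcal B_j,n},\qquad e_j(n)=\sum_{k:\,j(k)=j}\epsilon_k\alpha_k^n,$$
with fixed signs $\epsilon_k$.

By (D), the Gram matrix of the functions $t_{\mathcal B_j,n}$ tends to the identity. The hypothesis therefore gives $e_j(1+ms)=o(R^s)$ as $s\to\infty$, where $R=q^{m(w+1)/2}$. Write
$$e_j(1+ms)=\sum_\beta\gamma_{j,\beta}\,\beta^s,\qquad \gamma_{j,\beta}=\sum_{k:\ j(k)=j,\ \alpha_k^m=\beta}\epsilon_k\alpha_k .$$
Inverting a Vandermonde matrix expresses each $\gamma_{j,\beta}\beta^s$ as a fixed linear combination of finitely many consecutive values $e_j(1+ms),e_j(1+m(s+1)),\dots$. Hence $\gamma_{j,\beta}\beta^s=o(R^s)$, and so $\gamma_{j,\beta}=0$ whenever $|\beta|\ge R$.

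Now take $s=0$. The terms with $w_k\ge w+1$ cancel. Since the weights are integers, we are left with
$$t_{\mathcal L}=\sum_{k:\ w_k\le w}\epsilon_k\alpha_k\,t_{\mathcal B_{j(k)}}.$$
By (A), $\|t_{\mathcal L}\|_*\le q^{w/2}\sum_kc(\mathcal N_k)\ll q^{w/2}c(\mathcal L)$. ∎

The next result says that it suffices to test a matrix on atoms. It implies Theorem 2, because $\|t_{\mathcal A,n}\|\to1$ for every atom.

**Theorem 8.** *Let $\mathcal K$ be a complex on $\mathbb A^a\times\mathbb A^b$ and put $T_nf(y)=\sum_xt_{\mathcal K,n}(x,y)f(x)$. Let $w\in\mathbb Z$. Suppose that*
$$\langle T_nt_{\mathcal A,n},t_{\mathcal B,n}\rangle=o(q^{n(w+1)/2})$$
*for all atoms $\mathcal A$ on $\mathbb A^a$ and $\mathcal B$ on $\mathbb A^b$. Then $\|T\|_{\rm op}\ll c(\mathcal K)q^{w/2}$.*

*Proof.* The function $T_nt_{\mathcal A,n}$ is the trace function of $\mathrm{pr}_{2!}(\mathcal K\otimes \mathrm{pr}_1^*\mathcal A)$. This complex has complexity $O(c(\mathcal K)c(\mathcal A))$. Lemma 7 gives
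$$\|Tt_{\mathcal A}\|_*\ll c(\mathcal K)q^{w/2}c(\mathcal A),$$
with a constant independent of $\mathcal A$. By the definition of the norm,
$$\|Tf\|_*\ll c(\mathcal K)q^{w/2}\|f\|_*\qquad\text{for every }f.\tag{2}$$

The transpose $T^t$ satisfies the same hypothesis, since
$$\langle T_n^tt_{\mathcal B,n},t_{\mathcal A,n}\rangle=\langle T_nt_{\mathbb D\mathcal A,n},t_{\mathbb D\mathcal B,n}\rangle.$$
So (2) holds for $T^t$. By (1), it also holds for the adjoint $T^*g=\overline{T^t\bar g}$.

Take $f\ne0$ with $T^*Tf=\|T\|_{\rm op}^2f$. Then
$$\|T\|_{\rm op}^2\|f\|_*=\|T^*Tf\|_*\ll c(\mathcal K)^2q^w\|f\|_*.$$
Divide by $\|f\|_*>0$. ∎

Call an atom on $\mathbb A^a\times\mathbb A^b$ *split* if it is geometrically isomorphic to $\mathcal A\boxtimes\mathcal B$ for some atoms $\mathcal A,\mathcal B$. By (B), its trace function is then a scalar multiple of $t_{\mathcal A}\otimes t_{\mathcal B}$, a matrix of rank at most one.

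**Corollary 9.** *If an atom $\mathcal N$ on $\mathbb A^a\times\mathbb A^b$ is not split, then $\|t_{\mathcal N}\|_{\rm op}\ll c(\mathcal N)q^{-1/2}$.*

*Proof.* For $\mathcal K=\mathcal N$, the pairing in Theorem 8 equals $\langle t_{\mathcal N,n},t_{\mathbb D\mathcal A\boxtimes\mathcal B,n}\rangle$. This is $o(1)$ by (C) and (D). Take $w=-1$. ∎

## 4. The sharp regularity lemma

### 4.1. Counting functions

Let $\pi:Z\to\mathbb A^m$ be quasi-finite, with $Z$ and $\pi$ of size $O(1)$. By Bézout's theorem its geometric fibres have at most $r=O(1)$ points. We call
$$\nu_Z(x)=\#\{z\in Z(\mathbb F_q):\pi(z)=x\}$$
a *counting function*.

**Lemma 10.** *Suppose $\dim Z\le D$, and put $\mathcal L=\pi_!\overline{\mathbb Q}_\ell[D](D/2)$, so that $t_{\mathcal L}=(-1)^Dq^{-D/2}\nu_Z$. Every constituent of $\mathcal L$ has weight at most $0$. If $\mathcal N$ is a constituent of weight $0$, then:*

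1. *Every geometrically simple summand of $\mathcal N$ has support of dimension $D$.*
2. *On a dense open subset of its support, $\mathcal N=\mathcal G[D](D/2)$, where $\mathcal G$ is lisse and all its Frobenius eigenvalues are $r!$-th roots of unity.*

*Proof.* The complex $\pi_!\overline{\mathbb Q}_\ell$ is a sheaf in degree $0$ whose stalks are the permutation modules on the fibres. Its Frobenius eigenvalues are therefore $r!$-th roots of unity, and its support has dimension at most $D$. Thus $\mathcal L$ has weights $\le0$ and lies in ${}^pD^{\le0}$.

By (B), all constituents have weight $\le0$. Those of weight $0$ are the constituents of the pure quotient ${}^pH^0(\mathcal L)/W_{-1}$, which is geometrically semisimple. So each of its geometrically simple summands $\mathcal N'$ receives a nonzero morphism from $\mathcal L$ over $\overline{\mathbb F}_q$.

The complex $\mathcal L$ is concentrated in ordinary degree $-D$, while $\mathcal N'$ lies in degrees $\ge-\dim\operatorname{supp}\mathcal N'$. A nonzero morphism therefore forces $\dim\operatorname{supp}\mathcal N'\ge D$. This proves the first assertion.

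After removing a closed set of dimension less than $D$, the sheaf $\pi_!\overline{\mathbb Q}_\ell$ is lisse on a smooth scheme of pure dimension $D$. There $\mathcal N=\mathcal G[D](D/2)$ for a lisse subquotient $\mathcal G$ of this sheaf. This proves the second assertion. ∎

### 4.2. Definable sets

We use three standard facts about sets definable of complexity at most $M$, valid for $q$ large in terms of $M$.

**(M1)** Such a set is a Boolean combination of $O(1)$ sets $\{x:\exists t\ g(x,t)=0\}$, where $t$ is a single variable and $\deg g=O(1)$ [Ki; CDM].

**(M2)** If it is nonempty, it has $(\mu+O(q^{-1/2}))q^D$ elements. Here $(D,\mu)\in\mathbb Z_{\ge0}\times\mathbb Q_{>0}$ belongs to a finite set depending only on $M$ [CDM].

**(M3)** With $D$ as in (M2), it lies in a variety of dimension $D$ and size $O(1)$. This follows by compactness from the fact that, over a pseudofinite field, $D$ is the dimension of the Zariski closure [CDM; PS, §1].

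**Lemma 11.** *The indicator of such a set is a linear combination of $O(1)$ counting functions, with coefficients in a finite subset of $\mathbb Q$ depending only on $M$.*

*Proof.* Indicators of varieties of size $O(1)$ are counting functions. The product of two counting functions is a counting function, by taking the fibre product. By (M1), it is enough to treat $\{x:\exists t\ g(x,t)=0\}$.

Let $\nu(x)$ be the number of roots of $g(x,\cdot)$ in $\mathbb F_q$ if this polynomial is nonzero, and let $\nu(x)=0$ otherwise. Splitting according to the degree of $g(x,\cdot)$ writes $\nu$ as a sum of $O(1)$ counting functions. The required indicator is
$$1_{\{g(x,\cdot)\equiv0\}}+1-\prod_{i=1}^{\deg g}\Big(1-\frac{\nu(x)}i\Big).\qquad∎$$

### 4.3. Self-improvement of regularity

**Proposition 12.** *For every $M$ there are $\varepsilon>0$ and $C$ with the following property. Let $V,W\neq\varnothing$ and $E\subseteq V\times W$ be definable of complexity at most $M$, and let $\delta=|E|/(|V||W|)$. Suppose that*
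$$\big||E\cap(A\times B)|-\delta|A||B|\big|\le\varepsilon|V||W|$$
*for all $A\subseteq V$ and $B\subseteq W$. Then*
$$\|1_E-\delta1_{V\times W}\|_{\rm op}\le Cq^{-1/2}\sqrt{|V||W|}.$$

*Proof.* We may assume that $q$ is large. By (M2), $|V||W|\asymp q^D$ for some $D$. Also $\delta=\delta_0+O(q^{-1/2})$, where $\delta_0\in[0,1]$ lies in a finite set of rationals depending only on $M$. Put
$$k=1_E-\delta_01_{V\times W},$$
regarded as a matrix on the ambient space $\mathbb F_q^a\times\mathbb F_q^b$. It suffices to prove $q^{-D/2}\|k\|_{\rm op}\ll q^{-1/2}$.

*Step 1: a weak bound.* We have
$$\|k\|_{\rm op}^4\le\sum_{x',y'}k(x',y')\sum_{x,y}k(x,y)\,k(x,y')\,k(x',y).$$
The inner sum tests $k$ against a product of two $[-1,1]$-valued functions. Its absolute value is therefore at most $4(\varepsilon+O(q^{-1/2}))|V||W|$. Hence
$$q^{-D/2}\|k\|_{\rm op}\ll(\varepsilon+q^{-1/2})^{1/4}.\tag{3}$$

*Step 2: expansion in atoms.* By Lemma 11, $k$ is a combination of $O(1)$ counting functions $\nu_{Z_i}$, with coefficients from a fixed finite set. Multiply this identity by the indicator of the variety containing $V\times W$ given by (M3). We may then assume $\dim Z_i\le D$ for all $i$.

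Apply Lemma 10 to each $Z_i$, with a common value of $r$. By (E3), the constituents of negative weight contribute $O(q^{-1/2})$ in $\ell^2$ norm to $q^{-D/2}k$. The constituents that are not geometrically simple contribute zero. The remaining constituents are atoms.

Suppose that two of these atoms are geometrically isomorphic, so that they differ by a twist $\alpha^{\deg}$. Their common support is geometrically irreducible, so any dense open subset of it has $\mathbb F_{q^n}$-points for all large $n$. The second assertion of Lemma 10 gives $\alpha^{n\cdot r!}=1$ for all large $n$. Hence $\alpha^{r!}=1$.

Collect the geometrically isomorphic atoms and discard zero coefficients. We obtain
$$q^{-D/2}k=\sum_ja_j\,t_{\mathcal N_j}+R,\qquad\|R\|\ll q^{-1/2}.\tag{4}$$
Here the $\mathcal N_j$ are $O(1)$ pairwise geometrically non-isomorphic atoms of complexity $O(1)$. The nonzero coefficients $a_j$ lie in a finite set depending only on $M$. In particular, $|a_j|\asymp1$.

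*Step 3: no $\mathcal N_j$ is split.* By (4) and (D),
$$\langle q^{-D/2}k,t_{\mathcal N_j}\rangle=a_j+O(q^{-1/2}).$$
If $\mathcal N_j$ were split, then $t_{\mathcal N_j}$ would have rank at most one. The left side would then have absolute value at most $q^{-D/2}\|k\|_{\rm op}\|t_{\mathcal N_j}\|$. For $\varepsilon$ small and $q$ large, (3) would contradict $|a_j|\gg1$.

Corollary 9 now applies to every $\mathcal N_j$. Since $\|R\|_{\rm op}\le\|R\|$, equation (4) gives $q^{-D/2}\|k\|_{\rm op}\ll q^{-1/2}$. ∎

**Proof of Theorem 1.** For bounded $q$, the trivial partitions suffice. For large $q$, take the partitions of [Ta, Lemma 5], in the form valid in all characteristics [PS, Corollary 1.3]. The parts have the stated size and complexity, and every pair has discrepancy $O(q^{-1/4}|V_i||W_j|)$.

Proposition 12 therefore applies to each $E\cap(V_i\times W_j)$ once $q$ is large. Pair the resulting operator bound with $1_A$ and $1_B$. ∎

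## 5. Sparse graphs

**Proof of Theorem 3.** Let $d$ and $e$ be the relative dimensions of $\pi$ and $\rho$. The fibres are smooth and geometrically connected, hence geometrically irreducible. By the Lang–Weil estimate,
$$\#\rho^{-1}(y)(\mathbb F_{q^n})=q^{ne}(1-\eta_n(y)),\qquad\|\eta_n\|_\infty\ll q^{-n/2},$$
and similarly for $\pi$. In particular, the graph has no isolated vertices when $q$ is large.

The function $\eta_n$ is the trace function of $\overline{\mathbb Q}_\ell\oplus\rho_!\overline{\mathbb Q}_\ell(e)[1]$, which has complexity $O(1)$. For atoms $\mathcal B,\mathcal B'$ on $Y$, we have $\langle\eta_nt_{\mathcal B,n},t_{\mathcal B',n}\rangle=o(1)$. Lemma 7 gives $\|\eta t_{\mathcal B}\|_*\ll q^{-1/2}c(\mathcal B)$. Thus multiplication by $\eta$ has norm $O(q^{-1/2})$ for $\|\cdot\|_*$. By a Neumann series, for large $q$,
$$\|(1-\eta)^{-1}g\|_*\le2\|g\|_*\qquad\text{for every }g.\tag{5}$$

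The random walk consists of the averaging operator
$$Sf(y)=q^{-e}(1-\eta(y))^{-1}\sum_{\rho(z)=y}f(\pi(z))$$
and the analogous operator $S'$ in the opposite direction.

Consider the pairs $(f,g)$ with $f\circ\pi=g\circ\rho$ on $Z(\mathbb F_q)$. Let $U_X$ and $U_Y$ be the spaces of their first and second components. Each such pair satisfies $Sf=g$ and $S'g=f$. Hence $SU_X=U_Y$, $S'U_Y=U_X$, and $S'S$ is the identity on $U_X$.

Let $\mathcal A$ be an atom on $X$. There are two cases.

*Case 1: $\pi^\dagger\mathcal A$ is geometrically isomorphic to $\rho^\dagger\mathcal B$ for some atom $\mathcal B$ on $Y$.* Both are atoms by (C), so their trace functions are proportional. Thus $t_{\mathcal A}\in U_X$ and $St_{\mathcal A}\in U_Y$.

*Case 2: there is no such $\mathcal B$.* Put $\mathcal L=\rho_!\pi^*\mathcal A$. By (C) and (D), every atom $\mathcal B$ on $Y$ satisfies
$$|\langle t_{\mathcal L,n},t_{\mathcal B,n}\rangle|=q^{n(d+e)/2}|\langle t_{\pi^\dagger\mathcal A,n},t_{\rho^\dagger\mathcal B,n}\rangle|=o(q^{n(d+e)/2}).$$
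Lemma 7 with $w=d+e-1$, followed by (5), gives $\|St_{\mathcal A}\|_*\ll q^{(d-e-1)/2}c(\mathcal A)$.

Give $\mathbb C^{X(\mathbb F_q)}/U_X$ and $\mathbb C^{Y(\mathbb F_q)}/U_Y$ the quotient norms of $\|\cdot\|_*$. The two cases show that $S$ induces a map of norm $O(q^{(d-e-1)/2})$ between these spaces. By symmetry, $S'$ induces a map of norm $O(q^{(e-d-1)/2})$. So every eigenvalue of $S'S$ on the quotient is $O(q^{-1})$.

It follows that every eigenvalue of $S'S$ is either $1$ or $O(q^{-1})$. If $\lambda\neq0$ is an eigenvalue of the walk, then $\lambda^2$ is an eigenvalue of $S'S$. ∎

**Proof of Corollary 4.** We may assume that $q$ is large and $\sigma$ is irreducible. Apply Theorem 3 with
$$X=Y=\mathrm{GL}_m,\qquad Z=\mathrm{GL}_m\times V,\qquad\pi(g,v)=g\phi(v),\qquad\rho(g,v)=g.$$
Both maps are isomorphic to the projection with fibre $V$. The operator $S$ is the average of $R(\phi(v))$, where $R$ is the right regular representation of $\mathrm{GL}_m(\mathbb F_q)$, and $S'=S^*$.

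Since $\sigma$ is an orthogonal summand of $R|_G$, the norm of the average of $\sigma(\phi(v))$ is a singular value of $S$. It is therefore $1$ or $O(q^{-1/2})$. If it is $1$, then for some unit vector $\xi$ the unit vectors $\sigma(\phi(v))\xi$ have an average of norm $1$. They are then all equal. ∎

**Proof of Corollary 5.** The pair $(x,y_1)$ determines $y$ by polynomial formulas, and $(y,x_1)$ determines $x$ in the same way. So both projections of the edge variety are isomorphic to $\mathbb A^k\times\mathbb A^1\to\mathbb A^k$. The graph is $q$-regular. Theorem 3 gives the result for large $q$, and it is trivial for bounded $q$. ∎

## 6. Expanding polynomials

Let $J(a,a',b,b')$ be the Jacobian determinant of the map
$$\Phi(a,a',b,b')=\big(P(a,b),P(a',b),P(a,b'),P(a',b')\big),$$
which also underlies Tao's argument. The following estimate holds in every characteristic.

**Proposition 13.** *Suppose that $\deg P\le d$ and that $J$ is not the zero polynomial. There are sets $\Sigma_1,\Sigma_2\subseteq\mathbb F_q$ with $O_d(1)$ elements such that, for all $A\subseteq\mathbb F_q\setminus\Sigma_1$, $B\subseteq\mathbb F_q\setminus\Sigma_2$ and $S\subseteq\mathbb F_q$,*
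$$\#\{(a,b)\in A\times B:P(a,b)\in S\}\ll_d\frac{|A||B||S|}{q}+q^{1/4}\sqrt{|A||B||S|}.$$

*Proof.* We may assume that $q$ is large. Since $J\ne0$, both partial derivatives $P_x,P_y$ are nonzero. Let $H_0(a,a',b)$ be a nonzero coefficient of $J$ as a polynomial in $b'$, and put
$$H(a,a',b)=H_0(a,a',b)\,P_x(a,b)\,P_x(a',b).$$
Let $\Sigma_1$ be the set of $a$ for which $P_y(a,\cdot)$ is the zero polynomial. Let $\Sigma_2$ be the set of $b$ for which $H(\cdot,\cdot,b)$ is the zero polynomial. Both sets have $O(1)$ elements.

For a function $F$ on $\mathbb F_{q^n}^2$, define
$$T_nF(a,a')=\sum_{b:\ H(a,a',b)\ne0}F\big(P(a,b),P(a',b)\big).$$
The kernel of $T_n$ is the trace function of a compactly supported direct image of the constant sheaf on $\{H\ne0\}$. This complex has complexity $O(1)$.

When $H(a,a',b)\neq0$, the polynomial $P(\cdot,b)$ is nonconstant. Therefore
$$\sum_{H(a,a',b)\ne0}\big|F(P(a,b),P(a',b))\big|^2\le d^2q^n\|F\|^2.\tag{6}$$
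By Cauchy–Schwarz, $\|T_n\|_{\rm op}\le dq^n$.

*Step 1: only boundedly many atoms are exceptional.* Expand $\|T_nF\|^2$ as a sum over $(a,a',b,b')$. For each $(a,a',b)$ with $H\neq0$, only $O(1)$ values of $b'$ satisfy $J=0$. Moreover, the condition $J=0$ is symmetric in $b$ and $b'$. By the inequality $2|uv|\le|u|^2+|v|^2$ and (6), the terms with $J=0$ contribute $O(q^n\|F\|^2)$.

The remaining terms are indexed by
$$Z=\{H(a,a',b)\,H(a,a',b')\,J(a,a',b,b')\ne0\}.$$
On $Z$ the map $\Phi$ is étale, hence quasi-finite. Put $\mathcal L=(\Phi|_Z)_!\overline{\mathbb Q}_\ell[4](2)$. Then
$$\|T_nF\|^2=q^{2n}\langle t_{\mathcal L,n},\bar F\otimes F\rangle+O(q^n\|F\|^2).\tag{7}$$

Call an atom $\mathcal A$ on $\mathbb A^2$ *exceptional* if $\mathbb D\mathcal A\boxtimes\mathcal A$ is geometrically a summand of a weight $0$ constituent of $\mathcal L$. By (A) and (E2), there are $O(1)$ geometric classes of exceptional atoms, each of complexity $O(1)$. By Lemma 10, they have full support. Choose representatives $\mathcal A_1,\dots,\mathcal A_s$.

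Suppose that $\mathcal A$ is not exceptional. Then each constituent of $\mathcal L$ contributes $o(1)$ to $\langle t_{\mathcal L,n},t_{\mathbb D\mathcal A\boxtimes\mathcal A,n}\rangle$. For negative weight this follows from (E3), and for weight $0$ it follows from (B) and (D). Positive weights do not occur, by Lemma 10. So (7) gives
$$\|T_nt_{\mathcal A,n}\|=o(q^n).\tag{8}$$

*Step 2: removing the exceptional atoms.* Put
$$\Pi_nF=\sum_i\langle F,t_{\mathcal A_i,n}\rangle\,t_{\mathcal A_i,n}.$$
The kernel of $T_n\Pi_n$ is $\sum_i\overline{t_{\mathcal A_i,n}}\otimes T_nt_{\mathcal A_i,n}$. By (A) and (C), the kernels of $T_n(1-\Pi_n)$ are thus the trace functions of one complex of complexity $O(1)$.

If $\mathcal A$ is exceptional, then $\|(1-\Pi_n)t_{\mathcal A,n}\|=o(1)$ by (B) and (D). Otherwise $\|\Pi_nt_{\mathcal A,n}\|=o(1)$ and (8) holds. In both cases,
$$\|T_n(1-\Pi_n)t_{\mathcal A,n}\|=o(q^n).$$
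Theorem 8 with $w=1$ gives $\|T(1-\Pi)\|_{\rm op}\ll q^{1/2}$. Consequently,
$$\|TF\|\ll q^{1/2}\|F\|+q\sum_i|\langle F,t_{\mathcal A_i}\rangle|.\tag{9}$$

*Step 3: product functions.* For each $\mathcal A_i$ that is split, choose atoms $\mathcal B_i,\mathcal B_i'$ on $\mathbb A^1$ with $\mathcal A_i\cong\mathcal B_i\boxtimes\mathcal B_i'$ geometrically. Let $U$ be the span of the functions $t_{\mathcal B_i}$.

Suppose that $f\perp U$. Then $\langle f\otimes\bar f,t_{\mathcal A_i}\rangle$ vanishes when $\mathcal A_i$ is split. For the other $\mathcal A_i$ it is $O(q^{-1/2}\|f\|^2)$, by Corollary 9. So (9) gives
$$\|T(f\otimes\bar f)\|\ll q^{1/2}\|f\|^2\qquad(f\perp U).\tag{10}$$

Each $\mathcal B_i$ has full support and complexity $O(1)$, so $\|t_{\mathcal B_i}\|_\infty\ll q^{-1/2}$ by (E1). Taking one $\mathcal B_i$ from each geometric class gives a basis of $U$ with Gram matrix $I+O(q^{-1/2})$. Hence the orthogonal decomposition $1_S=f_0+f$, with $f_0\in U$ and $f\perp U$, satisfies
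$$\|f_0\|_\infty\ll|S|/q,\qquad\|f\|^2\le|S|.$$

*Step 4: the count.* The function $f_0$ contributes $O(|A||B||S|/q)$ to $\sum_{a\in A,\,b\in B}1_S(P(a,b))$. For $f$, Cauchy–Schwarz gives
$$\Big|\sum_{a\in A,\,b\in B}f(P(a,b))\Big|^2\le|B|\sum_{b\notin\Sigma_2}\ \sum_{a,a'\in A}f(P(a,b))\overline{f(P(a',b))}.\tag{11}$$
In the sum on the right, the terms with $H\ne0$ add up to $\langle T(f\otimes\bar f),1_{A\times A}\rangle$. By (10), this is $O(q^{1/2}|A||S|)$.

For each $b\notin\Sigma_2$, there are $O(q)$ pairs $(a,a')$ with $H(a,a',b)=0$. By Cauchy–Schwarz, the terms with $H=0$ therefore contribute at most
$$O(q^{1/2})\sum_b\sum_{a\in A}|f(P(a,b))|^2\ll q^{1/2}|A||S|.$$
The last step uses that $P(a,\cdot)$ is nonconstant for $a\notin\Sigma_1$. Thus (11) is $O(q^{1/2}|A||B||S|)$, as required. ∎

**Proof of Theorem 6.** Over an algebraically closed field of characteristic zero, $J=0$ implies that the image of $\Phi$ is not Zariski dense. By [Ta, Theorem 41], $P$ then has the form $Q(F(x)+G(y))$ or $Q(F(x)G(y))$. We may take $Q,F,G$ of degree at most $d$.

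For fixed $d$ this implication is a first-order sentence, so it holds in $\overline{\mathbb F}_p$ for all sufficiently large $p$. Hence $J\ne0$ under the hypotheses of the theorem.

Remove $\Sigma_1$ from $A$ and $\Sigma_2$ from $B$. If $C$ is large, at least half of each set remains. Proposition 13 with $S=P(A,B)$ gives
$$|A||B|\ll\frac{|A||B||S|}{q}+q^{1/4}\sqrt{|A||B||S|}.$$
Therefore $|S|\gg q$ or $|S|\gg|A||B|q^{-1/2}$. ∎
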